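\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\renewcommand{\thepart}{\Roman{part}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\title{The Pinned Distinct Distances Problem in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

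\begin{document}

\begin{abstract}
For $d\ge4$, every set of $N$ points in $\R^d$ contains a single point from which $N^{2/d-o(1)}$ distinct distances occur. This exponent is optimal. In $\R^3$ we obtain the exponent $11/17$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Erd\H{o}s \cite{Erd46} asked how few distances $N$ points can determine. In dimension $d\ge3$, a cubical piece of $\mathbb Z^d$ determines $O(N^{2/d})$. After Guth and Katz \cite{GK15} proved a nearly optimal bound in the plane, Tidor, Yu, and Zakharov \cite{TYZ26} proved the lower bound $N^{2/3-o(1)}$ in $\R^3$. A later preprint of OpenAI \cite{OAI26a} gives $c_dN^{2/d}$ for every $d\ge3$, which settles the order of the total number of distances.

These proofs count pairs of congruent segments. They do not show that many distances can be measured from one point. This stronger question is the \emph{pinned} distinct distances problem: writing
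\[\Delta_p(P)=\{\|p-x\|:x\in P\},\]
how large must $\max_{p\in P}|\Delta_p(P)|$ be? Aronov, Pach, Sharir, and Tardos \cite{APST04} obtained the exponent $77/141$ in $\R^3$. The best bounds known to us come from inserting the recent planar pinned bound $N^{1-o(1)}$ of \cite{OAI26b} into the recurrences of Solymosi and Vu \cite{SV08}. The resulting exponent is $3/5$ in $\R^3$, $5/11$ in $\R^4$, and $9/25$ in $\R^5$. In every dimension $d\ge3$ it is below the conjectured value $2/d$; see \cite{BCL26} for a recent discussion.

We prove the conjectured exponent in all dimensions $d\ge4$, and improve the exponent in $\R^3$.

\begin{theorem}\label{thm:main}
Let $\alpha_3=11/17$, and let $\alpha_d=2/d$ for $d\ge4$. For every $\eps>0$, every set $P$ of $N$ points in $\R^d$ contains a point $p$ with
\[|\Delta_p(P)|\gtrsim_{d,\eps}N^{\alpha_d-\eps}.\]
\end{theorem}

Applying the theorem to the set of exceptional points shows that all but $o(N)$ points of $P$ satisfy $|\Delta_p(P)|\ge N^{\alpha_d-\eps}$.

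The result has two limitations. It loses a factor $N^\eps$, which the unpinned bound of \cite{OAI26a} does not. Also, $11/17=0.647\ldots$ is less than $2/3$, so the pinned problem in $\R^3$ remains open and Theorem~\ref{thm:main} does not imply the main theorem of \cite{TYZ26}. Our proof uses none of the main theorems of \cite{TYZ26,OAI26a,OAI26b}.

\subsection{The bisector argument}
If every point sees few distances, then there are many isosceles triples $\|p-x\|=\|p-y\|$ with $x,y$ in the same small cell of a partition. Each is an incidence between $p$ and the bisector hyperplane of $x,y$. Solymosi and T\'oth \cite{ST06} used such an argument to obtain the exponent $2d/(d^2+1)$ for homogeneous sets. The loss comes from the possibility that many pairs share a bisector. This is measured by the \emph{bisector energy}, introduced in the plane by Lund, Sheffer, and de Zeeuw \cite{LSZ16}, which counts isosceles trapezoids.

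\subsection{New ideas}
Our main new ingredient is a recursion for the bisector energy. It gives the bound $N^{3-2/d+\eps}$ for $d\ge4$, once certain pairs on very rich circles are set aside (Theorem~\ref{thm:energy}).

The error term of the recursion counts intersection points of lines. To control it, we show that in any dimension an excess of intersection points is explained by varieties of bounded degree (Theorem~\ref{thm:lines}). Results of this kind were known in dimensions three \cite{GK15} and four \cite{GZ17}. Walsh's theorem \cite{Wal23} holds in all dimensions but involves varieties of arbitrary degree.

Finally, we remove the homogeneity assumption with a refinement of the Elekes--T\'oth bound \cite{ET05} on rich hyperplanes (Theorem~\ref{thm:flats}).

\section{Proof overview}

This section is informal. Suppose that $(x,y)$ and $(x',y')$ have the same bisector. The lines $xx'$ and $yy'$ meet at a point $z$ of the bisector. So $x,y$ lie on a sphere $S$ about $z$, and a homothety $h$ centered at $z$ carries them to $x',y'$. We call $(S,h)$ a \emph{bundle}. The useful fact is that \emph{any} two points of $S$ have the same bisector as their images.

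Cut $P$ into $D^d$ cells. A bundle visits about $D^{d-1}$ pairs of cells. At the cost of a factor $D^{d-1}$, we may therefore require that $x,y$ share a cell and that $x',y'$ share a cell. A bisector crosses about $D^{d-1}$ cells, so a second factor $D^{d-1}$ puts all four points in one cell. The energy then satisfies
\[T(N)\lesssim D^{3d-2}\,T(N/D^d)+O_D(\text{number of bundles}),\]
and the first term leads to the exponent $3-2/d$.

Part~\ref{part:i} proves the structure theorem for lines. Part~\ref{part:ii} uses it to show that only $N^{5/2+o(1)}$ bundles are needed, and carries out the recursion. The condition $d\ge4$ is the inequality $5/2\le3-2/d$. Part~\ref{part:iii} bounds the number of rich bisectors and deduces Theorem~\ref{thm:main}.

\section{Bisectors, bundles, and cells}

Fix $d\ge3$ and put $\sigma=\min\{2/d,1/2\}$. Implied constants may depend on the ambient dimension. Varieties are complex. The word \emph{circle} includes straight lines. For distinct $x,y\in\R^d$, write $H(x,y)$ for their bisector hyperplane.

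\begin{definition}
Let $P\subset\R^d$ have $N$ points. While some circle contains more than $\sqrt N$ unassigned points, make those points a \emph{class}. The remaining points form singleton classes. Write $x\sim y$ if $x,y$ are in the same class, and set
\[w_P(H)=|\{(x,y)\in P^2:x\not\sim y,\ H(x,y)=H\}|,\qquad T(P)=\sum_Hw_P(H)^2.\]
\end{definition}

There are at most $\sqrt N$ non-singleton classes, and their circles are distinct. Hence any circle contains at most $3\sqrt N$ points of $P$ outside a single class.

\begin{theorem}\label{thm:energy}
For any $N$-point set $P\subset\R^d$ and any such choice of classes, $T(P)\lesssim_\eps N^{3-\sigma+\eps}$.
\end{theorem}

\begin{definition}
A \emph{bundle} is a pair $(S,h)$ of one of two kinds. Either $S$ is a $(d-1)$-sphere and $h$ is a homothety about its center with ratio different from $0$ and $1$, or $S$ is a hyperplane and $h$ is a nonzero translation perpendicular to $S$.
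\end{definition}

Note that $(h(S),h^{-1})$ is then also a bundle.

\begin{lemma}\label{lem:bundle}
\begin{enumerate}[(a)]
\item If $(S,h)$ is a bundle and $x,y\in S$ are distinct, then $H(x,y)=H(hx,hy)$, and $(x,y,hx,hy)$ determines the bundle.
\item Given a circle $\gamma$ and a point $x'$, at most two bundles satisfy $\gamma\subset S$ and $x'\in h(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reflection in $H(x,y)$ commutes with $h$. The images of two points determine $h$, and $h$ together with one point of $S$ determines $S$. This proves (a).

If $\gamma$ is a line, then $h$ is the translation by the perpendicular from $\gamma$ to $x'$. Otherwise $h(\gamma)$ is the unique circle through $x'$ with the same axis as $\gamma$, and at most two homotheties or translations carry $\gamma$ onto it.
\end{proof}

A sphere or hyperplane \emph{crosses} a set if the sign ($-$, $0$, or $+$) of its defining polynomial is not constant on the set. The next lemma is a form of multilevel polynomial partitioning; compare \cite{MP15}.

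\begin{lemma}\label{lem:cells}
For $0<\eta<1/2$ there are integers $R,D_1,\dots,D_d$, with $D_e^\eta\ge4d$, such that the following holds. Every finite $P\subset\R^d$ splits into a set $P_0$ of at most $R$ points and \emph{pieces} $P_\alpha$. Each piece has a type $e\in\{1,\dots,d\}$, and at most $D_e^\eta/d$ pieces have type $e$. A piece of type $e$ is divided into \emph{cells} so that, with $D=D_e$:
\begin{enumerate}[(a)]
\item there are at most $D^{e+\eta}$ cells, each with at most $D^{\eta-e}|P|$ points;
\item a hyperplane or $(d-1)$-sphere crosses at most $D^{e-1+\eta}$ cells, and a $j$-dimensional sphere meets at most $D^{j+\eta}$ cells;
\item for all bundles $(S,h)$ but at most one, there are at most $D^{e-1+\eta}$ pairs of cells $(C,C')$ with $S\cap C\cap h^{-1}(C')\ne\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two standard facts. For finite $X\subset\R^e$ there is a nonzero polynomial of degree at most $D$ such that each component of the complement of its zero set contains $O(|X|/D^e)$ points of $X$ \cite[Theorem 4.1]{GK15}. If $Y$ is a variety of dimension at most $j$ and $f$ is a real polynomial of degree at most $2D$, then $Y(\R)\setminus Z(f)$ has $O_{\deg Y}(D^j)$ components \cite[Theorem A.2]{ST12}.

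Start with all of $P$ assigned to $\C^d$. Given points assigned to an irreducible $V$ of dimension $e\ge1$, project them generically to $\R^e$ and pull back a partitioning polynomial of degree at most $D_e$. This gives $f\notin I(V)$. The points off $Z(f)$ form a piece, whose cells are cut out by the components of $V(\R)\setminus Z(f)$. Assign the other points to components of $V\cap Z(f)$ and continue. The points that reach dimension zero form $P_0$.

The number and degrees of the $e$-dimensional varieties are bounded in terms of $D_{e+1},\dots,D_d$. So we can choose $D_d,\dots,D_1$ in turn with $D_e^\eta$ absorbing all constants. Now (a) is clear. For (b), apply the second fact to the intersection of $V$ with the sphere or hyperplane. One that crosses a cell meets the corresponding component and does not contain $V$.

For (c), apply the second fact to $Y=V\cap S\cap h^{-1}(V)$ and $f\cdot(f\circ h)$. Each component determines both cells. This suffices unless $Y=V$. In that case $S$ meets $h(S)$, so $h$ is the point reflection in the center of $S$. The nonempty bounded set $V(\R)$ has at most one center of symmetry, so there is at most one such bundle.
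\end{proof}

\part{Line--line incidences}\label{part:i}

The main result of this part is Theorem~\ref{thm:lines}. We first trap many lines in a variety cut out by equations of controlled degree. We then show that either this variety has bounded degree, or a rational function of controlled degree is constant along its lines.

\section{Equations for a variety}

Let $W\subset\C^n$ be irreducible of codimension $m$. For $1\le i\le m$, the \emph{partial degree} $\delta_i(W)$ is the least $t$ such that, in the common zero set of the polynomials of degree at most $t$ in $I(W)$, every component containing $W$ has codimension at least $i$. Put $\delta(W)=\delta_m(W)$ and $\delta(\C^n)=1$. The following results are due to Walsh \cite{Wal20}; proofs also appear in \cite[Lemmas 4.4, 4.8, and 4.10]{TYZ26}.

\begin{theorem}\label{thm:walsh}
\begin{enumerate}[(a)]
\item The variety $W$ is a component of some $Z(f_1,\dots,f_m)$ with $\deg f_i=\delta_i(W)$, and $\prod_i\delta_i(W)\lesssim\deg W$.
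\item Let $\delta\ge\delta(W)$ and $0<\rho\le1$. If $Y$ has pure dimension $\dim W-1$ and degree at most $\rho\delta\deg W$, then some polynomial of degree $O(\rho^{1/n}\delta)$ vanishes on $Y$ but not on $W$.
\end{enumerate}
\end{theorem}

The next lemma is a form of \cite[Theorem 4.1]{TYZ26}, which is proved there for $m\le2$. We prove it in general using deflation, a device from numerical algebraic geometry \cite{HW13}.

\begin{lemma}\label{lem:jac}
There are $f_1,\dots,f_m\in I(W)$ of degree $O(\delta(W))$ whose Jacobian has an $m\times m$ minor $J\notin I(W)$. In particular, near each point of $W\setminus Z(J)$, the set $Z(f_1,\dots,f_m)$ is smooth and equals $W$.
\end{lemma}

\begin{proof}
Start with the ideal $I$ generated by the polynomials in Theorem~\ref{thm:walsh}(a). By B\'ezout's theorem, its colength in the local ring of $\C^n$ along $W$ is $O(1)$. Suppose the Jacobian of its generators has generic rank $s<m$ on $W$. Adjoin all $(s+1)\times(s+1)$ minors; these vanish on $W$.

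We claim that the colength drops. Near a general $w\in W$, some $s$ generators with independent gradients define a manifold $X$ strictly containing $W$. Let $f$ be a generator whose restriction to $X$ has the least order of vanishing at $w$. This order is finite and positive. The minors formed from these $s$ generators and $f$ include the derivatives of $f$ along vector fields spanning the tangent space of $X$. One of them has smaller order on $X$, so it is not in the localization of $I$ at $w$. As $w$ is general, the claim follows.

The process therefore stops after $O(1)$ steps, and each step multiplies degrees by at most $n$.
\end{proof}

\section{Functions that are constant on lines}

\begin{proposition}\label{prop:integral}
Let $W\subset\C^n$ be irreducible of dimension $k\ge2$. At least one of the following holds.
\begin{enumerate}[(a)]
\item $\deg W=O(1)$, and a general point of $W$ lies on at least two lines in $W$.
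\item There are polynomials $a,b,g$ of degree $O(\delta(W))$, with $g\notin I(W)$ and $bJ$ dividing $g$, such that $a/b$ is nonconstant on $W$ but constant on every line of $W$ not contained in $Z(g)$.
\end{enumerate}
\end{proposition}

Step 1 below is a Cayley--Monge--Salmon argument in the spirit of \cite[Section 5]{TYZ26}. Step 3 adapts the use of chains of rational curves to bound the degrees of Fano varieties \cite{Nad91,KMM92}.

\begin{proof}
Order the coordinates so that $z_1,\dots,z_k$ are local coordinates on $W\setminus Z(J)$. Let $\partial_1,\dots,\partial_k$ be the corresponding derivations of $K=\C(W)$. Call an element of $K$ \emph{small} if it is a quotient of polynomials of degree $O(\delta(W))$. By Lemma~\ref{lem:jac} and Cramer's rule, $O(1)$ field operations and differentiations preserve smallness, with a larger implied constant.

\smallskip\noindent\textbf{Step 1: directions of lines.}
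Let $\nabla=\sum_i\theta_i\partial_i$ act on $K[\theta_1,\dots,\theta_k]$. Let $I_s$ be the homogeneous ideal generated by all $\nabla^jz_i$ with $2\le j\le s$. If $I_{s+1}\ne I_s$, the initial ideal gains a monomial of degree $s+1$ not divisible by the earlier ones. By the lemmas of Dickson and K\H{o}nig, $I_{s+1}=I_s$ for some $s=O(1)$. Then $I_s$ is stable under $\nabla$.

Let $\cD_0$ be the linear span of the zeros of $I_s$ over $\overline K$. Its reduced echelon basis is a definable function of the coefficients of the generators. By quantifier elimination in characteristic zero, this function is given piecewise by finitely many fixed rational expressions. So the basis has small entries in $K$, and we regard it as a set of rational vector fields on $W$.

Take the corresponding basis of linear forms $\omega$ annihilating $\cD_0$. By the effective Nullstellensatz, a bounded power of each $\omega$ lies in $I_s$. These memberships, and the memberships $\nabla^{s+1}z_i\in I_s$, are linear systems of bounded size. They therefore have certificates with small coefficients. Let $g_0$ be the product of $J$ and all denominators so far.

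Let $\cY\subset(W\setminus Z(g_0))\times\C^k$ be the zero set of the generators of $I_s$. All $\nabla^jz_i$ with $j\ge2$ vanish on $\cY$. Thus, for $\theta\ne0$, we have $(w,\theta)\in\cY$ exactly when $\theta$ is tangent to a line of $W$ through $w$. The certificates show that every such $\theta$ lies in $\cD_0(w)$. For general $w$, the fiber $\cY_w$ spans $\cD_0(w)$.

\smallskip\noindent\textbf{Step 2: a Wronskian.}
Let $t$ be a large constant, and let $v$ be the vector of all monomials in $z$ of degree at most $t$. Let $V$ be the smallest $K$-vector space containing $v$ and stable under differentiation by $\cD_0$. It is reached after $O(1)$ differentiations, so its reduced echelon basis has small entries. The derivative of a basis vector along $\cD_0$ lies in $V$ and has zeros in all pivot positions, so it is zero.

If some entry $a/b$ is nonconstant, then (b) holds with $g=bg_0$. Otherwise $V$ is defined over $\C$, and each complex linear form annihilating $V$ gives a polynomial vanishing on $W$. In that case the Hilbert function of $W$ satisfies $\mathrm{HF}_W(t)\le\dim V$.

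\smallskip\noindent\textbf{Step 3: bounding $\dim V$.}
Let $\cD$ be the closure of $\cD_0$ under Lie brackets, and let $k'$ be its rank. Work near a general point $w$, and let $X$ be the local leaf of $\cD$ through $w$ given by the Frobenius theorem. If a polynomial vanishes on $X$, then all its iterated derivatives along $\cD_0$ vanish at $w$. Hence $\dim V$ is at most the dimension of the space of restrictions to $X$ of polynomials of degree at most $t$.

Near $w$, the distribution $\cD_0$ has a frame of holomorphic vector fields $\xi_i$ whose trajectories are lines traversed at constant speed. Indeed, by generic smoothness, $\cD_0(w)$ has a basis consisting of points $\theta\in\cY_w$ at which $\cY\to W$ is a submersion. Extend each to a section of $\cY$ over a small hypersurface transverse to $\theta$, and then transport it along its own lines.

Let $f$ have degree at most $t$. In coordinates $(\tau,y)$ on $X$ with $\xi_i=\partial_\tau$, each $\partial_y^\beta f$ is a polynomial of degree at most $t$ in $\tau$. So if $f|_X$ vanishes to order $j$ at a point, it vanishes to order at least $j-t$ along the $\xi_i$-trajectory of that point. A submanifold of $X$ of dimension less than $k'$ cannot be everywhere tangent to all the $\xi_i$, since it would then be tangent to their brackets. We can therefore start at $w$ and flow out $k'$ times, gaining one dimension each time. It follows that if $f|_X$ has order greater than $k't$ at $w$, then $f|_X=0$. Thus $\dim V\le(k't+1)^{k'}$.

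\smallskip\noindent\textbf{Step 4: conclusion.}
Always $\mathrm{HF}_W(t)\ge\binom{t+k}{k}$. If $\deg W>t$, generic projection to a hypersurface gives $\mathrm{HF}_W(t)\ge\binom{t+k+1}{k+1}$. For $t$ large in terms of $n$, Steps 2 and 3 therefore force $k'=k$ and $\deg W\le t$. Since $k'\ge2$, the rank of $\cD_0$ is at least two. So (a) holds.
\end{proof}

\section{A structure theorem for lines}

\begin{theorem}\label{thm:lines}
For each $n$ there are $C_0,c_0>0$ with the following property. Let $0<c\le c_0$, and let $E\ge1$ be an integer. Every finite set $\cL$ of lines in $\C^n$ can be partitioned into \emph{blocks} so that:
\begin{enumerate}[(i)]
\item $O_c(E|\cL|\log|\cL|)$ points lie on lines from two different blocks;
\item each non-singleton block $L$ lies in an irreducible variety $W$ of dimension $k\ge2$ and degree at most $C_0$, whose general point lies on at least two lines in $W$;
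\item for such a block, a polynomial of degree at most $E$ outside $I(W)$ vanishes on fewer than $c|L|$ lines of $L$.
\end{enumerate}
In particular, $|L|\gtrsim E^{k-1}$.
\end{theorem}

\begin{proof}
The last assertion holds because (iii) gives $(E+1)|L|\ge\mathrm{HF}_W(E)\ge\binom{E+k}k$.

We induct on $|\cL|$. The first part of the argument follows \cite{Wal23} and \cite[Section 7]{TYZ26}. Call a nontrivial partition of $\cL$ \emph{cheap} if the number of points on lines from different parts is $O(E)$ times the number of lines in parts of size at most $(1-c)|\cL|$. If a cheap partition exists, we apply the induction hypothesis to its parts. The logarithm drops by at least $c$ on the small parts, which pays for the new points.

Assume there is no cheap partition. Then $|\cL|$ is large, since otherwise the partition into singletons is cheap. Put $E_j=B^jE$ for a large constant $B$. Splitting $\cL$ according to containment in a zero set shows that
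\begin{equation}\label{eq:all}
\text{a polynomial of degree at most $E_n$ vanishing on $c|\cL|$ lines vanishes on all of $\cL$.}
\end{equation}

We construct irreducible varieties $\C^n=W_0\supset W_1\supset\cdots$, where $W_j$ has codimension $j$ and contains at least $\kappa_j|\cL|$ of the lines. Each $\kappa_j>0$ depends only on $n$, and $c_0$ will be much smaller. Given $W_j$, let $g_{j+1}$ be a polynomial of least degree $t_{j+1}$ that vanishes on $\cL$ but not on $W_j$. These degrees are nondecreasing. Stop if $t_{j+1}>E_{j+1}$. Otherwise $W_{j+1}$ will be a component of $W_j\cap Z(g_{j+1})$.

First observe that $\delta(W_j)\lesssim t_j$, where $t_0=1$. Indeed, for $i\le j$, a polynomial of degree less than $t_i$ that vanishes on $W_j$ vanishes on $\cL$ by \eqref{eq:all}, and hence on $W_{i-1}$. So $\delta_i(W_j)\ge t_i$. On the other hand, $\prod_i\delta_i(W_j)\lesssim\deg W_j\le\prod_it_i$.

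The components of $W_j\cap Z(g_{j+1})$ have total degree at most $G=t_{j+1}\deg W_j$. By Theorem~\ref{thm:walsh}(b), there is $\rho=\rho(n)>0$ such that any union of components of degree at most $2\rho G$ lies in the zero set of a polynomial outside $I(W_j)$ of degree less than $t_{j+1}$. By minimality and \eqref{eq:all}, such a union contains fewer than $c|\cL|$ lines. The components of degree at most $\rho G$ can be grouped into $2/\rho$ such unions, and there are at most $1/\rho$ other components. For $c\le\rho\kappa_j/4$, one of the latter contains $\rho\kappa_j|\cL|/2$ lines. Take it as $W_{j+1}$.

An irreducible curve contains at most one line, so the process stops at some $W=W_j$ of dimension at least two. We have $\delta(W)\lesssim E_j$. Moreover, each polynomial outside $I(W)$ of degree at most $E_{j+1}$ vanishes on fewer than $c|\cL|$ lines. Apply Proposition~\ref{prop:integral}.

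In case (a), $W$ is cut out by polynomials of bounded degree, so it contains all of $\cL$ by \eqref{eq:all}. Then $\cL$ itself is a block.

In case (b), let $\cL'$ consist of the lines of $\cL$ in $W$ but not in $Z(g)$. Thus $|\cL'|\ge(\kappa_j-c)|\cL|\ge c|\cL|$. Partition $\cL'$ by the value $\lambda$ of $a/b$, and take $\cL\setminus\cL'$ as one more part. Since $a-\lambda b\notin I(W)$, all parts have size at most $(1-c)|\cL|$. The polynomials of Lemma~\ref{lem:jac} vanish on $\cL$ by \eqref{eq:all}, so a line of $\cL$ outside $W$ meets $W$ only in $Z(J)$. Hence every point on lines from two parts is a zero of $g$ on a line of $\cL'$. This partition is cheap, a contradiction.
\end{proof}

\part{Bisector energy}\label{part:ii}

In this part we prove Theorem~\ref{thm:energy}. We bound the number of bundles in Section~\ref{sec:bundles} and run the recursion in Section~\ref{sec:recursion}.

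\section{Counting bundles}\label{sec:bundles}

\begin{proposition}\label{prop:bundles}
Let $P\subset\R^d$ have $N\ge2$ points. There is a set $\cB$ of $O(N^{5/2}\log^6N)$ bundles with the following property. If $x,y,x',y'\in P$ satisfy $H(x,y)=H(x',y')$, $x\not\sim y$, and $x\ne x'$, then some $(S,h)\in\cB$ has $x,y\in S$, $hx=x'$, and $hy=y'$.
\end{proposition}

\subsection{Reduction to null lines}
We may assume that $N$ is large. As in the planar argument of \cite{MPPRS22}, we sort trapezoids by the length of their legs. Give $\C^{d+1}$ the quadratic form $\langle z,z\rangle=x\cdot x-t^2$, where $z=(x,t)$. For $x,x'\in P$ at distance $r>0$, let $\ell_{xx'}$ be the null line through $(x,0)$ and $(x',r)$. Let $\cL_r$ be the set of these lines, so that $\sum_r|\cL_r|\le N^2$.

Consider a quadruple as in the proposition, with bisector $H$. If $x'-x$ is parallel to $H$, the quadruple comes from the translation bundle determined by $x,x'$. There are at most $N^2$ such bundles. Otherwise the mirror-image lines $\ell_{xx'},\ell_{yy'}\in\cL_r$ meet at a point $(o,t)\in H\times\R$, with $t\ne0,r$. The required bundle consists of the sphere of center $o$ and radius $|t|$ and the homothety of ratio $1-r/t$.

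Call a point \emph{essential} for $L\subset\cL_r$ if it lies on two lines $\ell_{xx'},\ell_{yy'}\in L$ with $x\not\sim y$. It suffices to bound the number of essential points of $\cL_r$, summed over $r$.

Apply Theorem~\ref{thm:lines} to each $\cL_r$, with $E=\lceil\sqrt N\log^2N\rceil$ and a small constant $c$. Intersections between different blocks contribute $O(N^{5/2}\log^3N)$. Let $L$ be a non-singleton block, with variety $W$ of dimension $k$. Then
\begin{equation}\label{eq:size}
|L|\gtrsim(\sqrt N\log^2N)^{k-1},
\end{equation}
so $k\le4$. The variety $W$ is defined over $\R$, because the equations of its conjugate vanish on $L$. Multiplying equations together, we obtain from Theorem~\ref{thm:lines}(iii) that
\begin{equation}\label{eq:dense}
\text{$O(\sqrt N)$ proper subvarieties of $W$ of bounded degree cover fewer than $c|L|$ lines of $L$.}
\end{equation}

We may assume that the form is nondegenerate on a general tangent space of $W$. Otherwise it is degenerate at every smooth point. A real subspace containing two independent null vectors is nondegenerate, so the lines of $L$ then meet only at singular points of $W$. The lines outside the singular locus contribute $O(|L|)$ points. Fewer than $c|L|$ lines remain, and we apply Theorem~\ref{thm:lines} to them again. The costs of repeating this step form a geometric series.

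\subsection{Two-dimensional blocks}
The next lemma applies to blocks produced with any $E\ge C_0$, and does not use nondegeneracy.

\begin{lemma}\label{lem:two}
A block $L$ with $k=2$ has $O(|L|\sqrt N)$ essential points.
\end{lemma}

\begin{proof}
Assume $|L|\ge9$. A surface with two lines through a general point is a plane or a smooth quadric in a $3$-flat. In the second case, at most two lines of $W$ share a direction, so $L$ has at least five real null directions. The conic of $W$ at infinity must then be the null conic of the $3$-flat. In either case, the points $x$ with $\ell_{xx'}\in L$ lie on the circle $W(\R)\cap\{t=0\}$, and each is on at most two lines of $L$. So all but $6\sqrt N$ of the lines start in a single class. Every essential point lies on one of these exceptional lines.
\end{proof}

\subsection{Blocks of dimension three and four}
Give $\C^{d+3}$ the quadratic form $\langle z,z\rangle-ab$ in coordinates $(a,z,b)$, and put $\hat z=(1,z,\langle z,z\rangle)$. Then $\hat z$ and $\hat w$ are orthogonal exactly when $z-w$ is null. Null lines lift to straight lines.

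\begin{lemma}\label{lem:span}
If $k\in\{3,4\}$, then $\{\hat z:z\in W\}$ spans a nondegenerate subspace $U$ of dimension $k+2$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the variety of pairs $(x,x')\in\C^{2d}$ for which the line through $(x,0)$ and $(x',r)$ is null and lies in $W$. It has bounded degree.

The lines of a product $V\times V'\subset\Omega$ cannot sweep out a dense subset of $W$. Indeed, differentiating $(x-x')\cdot(x-x')=r^2$ shows that the direction of the line is orthogonal to $T_xV$ and $T_{x'}V'$. It is also orthogonal to itself, so the general tangent space of the swept variety is degenerate.

Split $\Omega$ into $O(1)$ irreducible locally closed sets of bounded degree, on each of which both projections have fibers of constant dimension. One of them, $\Lambda$, accounts for at least $2c|L|$ lines of $L$, provided $c$ is small. By \eqref{eq:dense}, its lines sweep out a dense subset of $W$. Let $f,f'$ be its fiber dimensions over $x$ and $x'$.

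We claim that $f,f'\ge k-2$. If $f=0$, then $|L|\lesssim N$, contrary to \eqref{eq:size}. Suppose $k=4$ and $f=1$. Distinct irreducible curves of bounded degree share $O(1)$ points. So, for a suitable constant $C$, only $O(\sqrt N)$ of the irreducible curves occurring in the fibers contain more than $C\sqrt N$ points of $P$. The other curves account for $O(N^{3/2})=o(|L|)$ lines. For each rich curve $\gamma$, the product $\{x:\{x\}\times\gamma\subset\Omega\}\times\gamma$ sweeps out a proper subvariety of bounded degree. This contradicts \eqref{eq:dense}. The argument for $f'$ is the same.

The projection of $\Lambda$ to the $x$-coordinate has dimension at least $f'$, and equality would make $\Lambda$ dense in a product. Thus $\dim\Lambda\ge f+f'+1\ge2k-3$. Through a general point of $W$ there is therefore a family of null lines of dimension at least $k-2$. The null tangent directions form an irreducible quadric of that dimension, so every null tangent line lies in $W$.

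We finish with the classical argument for umbilic submanifolds. In local coordinates put $g_{ij}=\langle\partial_iz,\partial_jz\rangle$. The second fundamental form of $\hat z$ vanishes on null vectors. So there is a vector function $\nu$ with $\partial_i\partial_j\hat z\equiv g_{ij}\nu$ modulo $\hat z,\partial_1\hat z,\dots,\partial_k\hat z$. Let $U$ be the span of these $k+1$ vectors and $\nu$. Symmetry of third derivatives gives $g_{ij}\partial_l\nu\equiv g_{lj}\partial_i\nu$ modulo $U$. Contracting with the inverse of $(g_{ij})$ gives $(k-1)\partial_l\nu\in U$. Hence $U$ is constant. Finally, $\hat z$ is orthogonal to itself and to each $\partial_i\hat z$, and its product with $\nu$ is $-1$. So the Gram matrix of the $k+2$ spanning vectors is invertible.
\end{proof}

The next proof uses Lie's line--sphere correspondence, which was applied to incidence problems by Zahl \cite{Zah22}.

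\begin{lemma}
The case $k=4$ does not occur.
\end{lemma}

\begin{proof}
The null quadric in $\mathbb P(U)$ is a Klein quadric. Its points correspond to lines in $\mathbb P^3$, and orthogonal points correspond to intersecting lines. The endpoints $(x,0)$ and $(x',r)$ of the lines in $L$ thus give at most $2N$ lines in $\mathbb P^3$. Endpoints at the same height give skew lines. Hence the members of $L$ give $|L|$ distinct intersection points.

Apply Theorem~\ref{thm:lines} in a generic affine chart of $\mathbb P^3$, with $E$ a large constant multiple of $\sqrt N$. Only $O(N^{3/2}\log N)=o(|L|)$ intersections involve different blocks. The non-singleton blocks are two-dimensional and have $\gtrsim\sqrt N$ lines each, so there are $O(\sqrt N)$ of them. A plane contains at most two of our lines, so each such block lies in a smooth quadric. Its rulings are two conics in $\mathbb P(U)$. The lines of $L$ that join points of these conics lie in a variety of bounded degree and dimension at most three. This contradicts \eqref{eq:dense}.
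\end{proof}

For $k=3$ we use the Guth--Katz energy bound \cite{GK15} in the form of \cite[Theorem 11.12]{TYZ26}. If $B,B'$ are sets of at most $N$ points in a plane or on a $2$-sphere, and $n_r(B,B')$ counts the pairs in $B\times B'$ at distance $r$, then
\begin{equation}\label{eq:gk}
\sum_rn_r(B,B')^2\lesssim|B||B'|N\log N.
\end{equation}

\begin{lemma}\label{lem:three}
Summing over all $r$ and all blocks with $k=3$, we have $\sum|L|^2\lesssim N^3\log^6N$.
\end{lemma}

\begin{proof}
The subspace $U\cap\{a=t=0\}$ is real and three-dimensional. So, as $\ell_{xx'}$ ranges over $L$, the points $(x,\|x\|^2)$ and $(x',\|x'\|^2)$ lie in two parallel $3$-flats of $\R^{d+1}$. Their preimages $S,S'\subset\R^d$ are either parallel $2$-planes, or $2$-spheres in parallel $3$-flats with centers on a common normal. We call such $S,S'$ \emph{parallel}, allowing $S=S'$. Distinct surfaces parallel to $S$ are disjoint. Identify $S$ and $S'$ with one plane or unit sphere by translating and rescaling. The distance between $x\in S$ and $x'\in S'$ is a strictly increasing function of the distance between their images. So \eqref{eq:gk} holds for $B\subset S$ and $B'\subset S'$.

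For each surface $S$ that occurs, exhaust $P\cap S$ by repeatedly removing the points on a circle of $S$ that contains the most remaining points. For dyadic $u$, let the \emph{layer} $B$ with parameter $u$ be the union of the removed groups with sizes in $[u,2u)$. It consists of at most $|B|/u$ groups, and it has fewer than $2u$ points on any circle of $S$.

Call $B$ \emph{heavy} if $|B|^2\ge4uN$. Two heavy layers $B_1,B_2$ with parameter $u$ on different surfaces share at most $2u\le|B_1||B_2|/(2N)$ points. By Cauchy--Schwarz, the total size $m$ of the heavy layers with parameter $u$ satisfies $m^2/N\le m+m^2/(2N)$. So $m\le2N$, and all heavy layers together have total size $O(N\log N)$.

For each block $L$, some layers $B\subset S$ and $B'\subset S'$ are joined by $\gtrsim|L|/\log^2N\gtrsim N\log^2N$ of its lines. By symmetry assume $|B|\ge|B'|$. Given a circle of $S$, all but at most two points of $S'$ are at distance $r$ from at most two of its points. Therefore $n_r(B,B')\le2|B|^2/u+2|B|$, and $B$ is heavy. Since the blocks are disjoint, \eqref{eq:gk} gives
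\[\sum|L|^2\lesssim\log^4N\sum_{B\text{ heavy}}\ \sum_{S'\text{ parallel to }S}\ \sum_rn_r(B,P\cap S')^2\lesssim N^3\log^6N.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bundles}]
Blocks with $k=2$ contribute $O(N^{5/2})$ essential points by Lemma~\ref{lem:two}. To a block $L$ with $k=3$, apply Theorem~\ref{thm:lines} once more, with $E$ a large constant multiple of $|L|^{1/2}$. All resulting non-singleton blocks are two-dimensional. By Lemma~\ref{lem:two} and \eqref{eq:size}, the number of essential points of $L$ is
\[\lesssim|L|^{3/2}\log N+|L|\sqrt N\lesssim N^{-1/2}|L|^2.\]
Now sum using Lemma~\ref{lem:three}.
\end{proof}

\section{The energy recursion}\label{sec:recursion}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Assume $\eps\le1$. Put $\tau=3-\sigma+\eps$ and $\eta=\eps/20$. We prove $T(P)\le KN^\tau$ by induction on $N$, for a large $K=K(d,\eps)$. Take $\cB$ from Proposition~\ref{prop:bundles}, and split $P$ by Lemma~\ref{lem:cells}. For each piece, and also for $P_0$, set
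\[A_\alpha(S,h)=S\cap P_\alpha\cap h^{-1}(P_\alpha),\qquad U_\alpha=N^2+\sum_{(S,h)\in\cB}|A_\alpha(S,h)|^2.\]
Let $w_{\alpha\beta}(H)$ count the pairs contributing to $w_P(H)$ that lie in $P_\alpha\times P_\beta$. By Proposition~\ref{prop:bundles},
\[\sum_Hw_{\alpha\beta}(H)^2\le N^2+\sum_{\cB}|A_\alpha||A_\beta|\le(U_\alpha U_\beta)^{1/2}.\]
The triangle inequality in $\ell^2$ then gives
\begin{equation}\label{eq:pieces}
T(P)^{1/4}\le\sum_\alpha U_\alpha^{1/4}.
\end{equation}

Clearly $U_0\le N^2+R^2|\cB|$. Fix a piece of type $e$ and write $D=D_e$. The exceptional bundle of Lemma~\ref{lem:cells}(c) contributes at most $N^2$. For every other bundle, $A_\alpha$ splits into at most $D^{e-1+\eta}$ sets $A=S\cap C\cap h^{-1}(C')$. Hence $|A_\alpha|^2\le D^{e-1+\eta}\sum_A|A|^2$.

Give each cell its own classes. Call $(x,y)\in A^2$ \emph{separated} if $x\not\sim y$ in $C$ and $hx\not\sim hy$ in $C'$. We bound $\sum_\cB\sum_A|A|^2$ in three cases.

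The sets with $|A|<8$ contribute $O_\eta(|\cB|)$.

Suppose that $|A|\ge8$ and fewer than half of its pairs are separated. Then one class $\Gamma$ contains more than a quarter of $A$ or of $h(A)$. By symmetry, consider the former. The circle $\gamma$ of $\Gamma$ has three points on $S$, so $\gamma\subset S$. By Lemma~\ref{lem:bundle}(b), the numbers $|\Gamma\cap h^{-1}(P)|$ sum to at most $2N$ over the bundles with $\gamma\subset S$. Their squares therefore sum to at most $2N|\Gamma|$. Summing over the classes of all cells, this case contributes $O(N^2)$.

The remaining sets contribute at most twice the number of separated pairs. By Lemma~\ref{lem:bundle}(a), that number is at most
\[\sum_H\Big(\sum_Cw_C(H)\Big)^2\le D^{e-1+\eta}\sum_CT(C),\]
since $w_C(H)>0$ implies that $H$ crosses $C$.

Combining the cases with the induction hypothesis gives
\begin{align*}
U_\alpha&\le2D^{3e-2+3\eta}K(D^{\eta-e}N)^\tau+O_\eta(N^{5/2}\log^6N)\\
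&\le D^{-12\eta}KN^\tau+O_\eta(N^{5/2}\log^6N).
\end{align*}
Here we used $e\sigma\le2$ and $\tau\le4$. At most $D^\eta/d$ pieces have type $e$, so \eqref{eq:pieces} yields
\[T(P)^{1/4}\le\tfrac12(KN^\tau)^{1/4}+O_\eta\big((N^{5/2}\log^6N)^{1/4}\big).\]
Since $\tau>5/2$, the induction closes for large $K$.
\end{proof}

\part{Rich flats}\label{part:iii}

We now count the flats that contain many pins, and combine this count with Theorem~\ref{thm:energy}.

\section{Counting rich flats}

A nonempty multiset in a flat $F$ is \emph{balanced in $F$} if no proper subflat contains more than half of it. Given a multiset $Q$ of size at most $N$ in a real affine space, call $F$ \emph{$k$-spanned} if some submultiset of $Q$ of size at least $k$ is balanced in $F$. We use two elementary facts.
\begin{enumerate}[(F1)]
\item A $g$-flat containing $k$ elements of $Q$ has a $2^{-g}k$-spanned subflat. Indeed, pass to a proper subflat containing more than half of the elements for as long as possible.
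\item A $g'$-flat lies in at most $(2N/k)^{g-g'}$ $k$-spanned $g$-flats. Indeed, each of these can be generated by adjoining $g-g'$ elements in turn, with at least $k/2$ choices at every step.
\end{enumerate}

\begin{theorem}\label{thm:flats}
Let $A,\Theta\ge1$. Suppose that every $f$-flat with $0\le f\le g$ contains at most $A\Theta^f$ elements of $Q$. If $k\ge N/\Theta$, then the number of $k$-spanned $g$-flats is
\[O_{g,\eps}(N^{1+\eps}A\Theta^g/k^2).\]
\end{theorem}

The Elekes--T\'oth bound \cite{ET05} contains a term $(N/k)^g$ that is too large for our purposes. We first remove that term, at the price of forbidding a few lines through each point.

\begin{lemma}\label{lem:companions}
Let $Q$ be a set of $N$ points. Each $p\in Q$ can be given $O_{g,\eps}(\log^g(2N))$ \emph{companions} in $Q\setminus\{p\}$ so that the following holds. Suppose each flat $F$ in a family of $g$-flats has a subset $Q_F\subset Q$ balanced in $F$, and no point of $Q_F$ has a companion in $F$. Then
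\[\sum_F|Q_F|^{g+2}\le K_{g,\eps}N^{g+1+\eps}.\]
\end{lemma}

\begin{proof}
The case $g=0$ is trivial. We induct on $g$ and then on $N$, which we may assume is large. Let $q$ be a large constant. Project generically to $\R^{g+1}$ and apply Matou\v{s}ek's partition theorem \cite{Mat92}. It divides $Q$ into at most $q$ parts, each of size between $2$ and $4N/q$, such that every $g$-flat spanned by points of $Q$ contains some but not all points of only $O(q^{g/(g+1)})$ parts.

Give $p$ the following companions: one other point of its part, its inductively defined companions within its part, and its companions in $Q$ for each $g'<g$ with $\eps/2$ in place of $\eps$. A part contained in $F$ is then disjoint from $Q_F$. So $Q_F$ meets $O(q^{g/(g+1)})$ parts.

First consider those $F$ for which at least half of $Q_F$ lies in parts $C$ with $Q_F\cap C$ balanced in $F$. By H\"older's inequality, $|Q_F|^{g+2}\lesssim q^g\sum_C|Q_F\cap C|^{g+2}$, summed over those parts. By induction these flats contribute $O(q^{-\eps})K_{g,\eps}N^{g+1+\eps}$. For large $q$, this is at most half the desired bound.

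For any other $F$, some proper subflat contains $|Q_F|/(4q)$ points of $Q_F$. By (F1), some subflat of dimension $g'<g$ has a balanced subset of $Q_F$ of size $\gtrsim_q|Q_F|$. Restrict to $k\le|Q_F|<2k$. By the statement for $g'$, there are $O_{q,\eps}(N^{g'+1+\eps/2}/k^{g'+2})$ such subflats. By (F2), the corresponding flats $F$ contribute $O_{q,\eps}(N^{g+1+\eps/2})$. Summing over $g'$ and dyadic $k$ closes the induction.
\end{proof}

We handle the forbidden lines by taking a generic section. The next lemma is a case of Lov\'asz's description of Dilworth truncation \cite{Lov77}.

\begin{lemma}\label{lem:section}
Given finitely many lines, a generic hyperplane $\Pi$ has the following property. For every $f$-flat $\Psi\subset\Pi$, the given lines that meet $\Psi$ are covered by at most $2^{f+1}$ flats of dimension at most $f+1$.
\end{lemma}

\begin{proof}
Use homogeneous coordinates, with $\Pi=\ker\phi$. The line spanned by $a_i,b_i$ meets $\Pi$ at $v_i=b_i-\phi(b_i)a_i/\phi(a_i)$. Scale so that $\phi(a_i)=1$. Choose a maximal independent set among the $v_i$ in $\Psi$; it has at most $f+1$ members. Any $v_0$ in $\Psi$ equals $\sum_{i\in I}c_iv_i$ for a subset $I$ of this set, with all $c_i\ne0$.

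By genericity, this relation persists as $\phi$ varies, with smoothly varying coefficients. The derivative of $v_i$ in the direction $\psi$ is $-\psi(v_i)a_i$. Choosing $\psi$ dual to $v_i$ shows that $a_0-a_i\in\operatorname{span}\{v_j:j\in I\}$ for each $i\in I$. So the line of $v_0$ lies in the span of these $v_j$ and any one $a_i$. This gives a flat of dimension $|I|$ that depends only on $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flats}]
We induct on $g$, absorbing powers of $\log N$ into $N^\eps$. For $g=0$ the count is at most $N/k$, and it is zero unless $k\le A$.

Let $g\ge1$. Sort the points of $Q$ into dyadic ranges of multiplicity, and apply Lemma~\ref{lem:companions} to the underlying set of each range. Let $m\lesssim\log^g(2N)$ bound the number of ranges plus the number of companions of any point. Put $B=2^{g+2}m$.

Suppose that a $k$-spanned flat $F$ has a proper subflat containing $k/B$ elements of $Q$. By (F1), it has a $k/(2^gB)$-spanned subflat of some dimension $g'<g$. By induction, with $2^gB\Theta$ in place of $\Theta$, there are $\lesssim N^{1+\eps}A\Theta^{g'}/k^2$ such subflats. By (F2), each lies in at most $(2\Theta)^{g-g'}$ flats $F$. So we may restrict to those $F$ whose proper subflats each contain fewer than $k/B$ elements. By pigeonholing, one of two cases holds for each of them.

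In the first case, at least $k/m$ elements of $Q\cap F$ have multiplicity in one range $[u,2u)$ and have no companion in $F$. Their underlying set has size at least $k/(2um)$ and is balanced in $F$. Also $u\le A$. By Lemma~\ref{lem:companions}, the number of these flats is, up to logarithmic factors, at most
\[\frac{(N/u)^{g+1+\eps}}{(k/u)^{g+2}}\le\frac{N^{1+\eps}A\Theta^g}{k^2}.\]

In the second case, for some $i$, at least $k/m$ elements $p\in Q\cap F$ have their $i$-th companion in $F$. Fix $i$. Replace each element of $Q$ that has an $i$-th companion by the point where the line joining them meets a generic hyperplane $\Pi$. By Lemma~\ref{lem:section}, the new multiset has at most $2^gA\Theta^{f+1}$ elements in each $f$-flat with $f<g$. The same lemma shows that a proper subflat of $F\cap\Pi$ receives at most $2^gk/B\le k/(2m)$ of the selected elements of $F$. Thus $F\cap\Pi$ is a $(k/m)$-spanned $(g-1)$-flat. Distinct flats $F$ have distinct sections. The induction hypothesis, with parameters $2^gA\Theta$ and $m\Theta$, gives the required bound.
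\end{proof}

\section{Proof of the main theorem}

Fix a small $\eta>0$. Write $X\la Y$ for $X\le C_\eta N^{C\eta}Y$, where $C$ depends only on $d$.

\subsection{Nested partitions}

\begin{lemma}\label{lem:nested}
Every $N$-point set $P\subset\R^d$ has a subset $P'$ with $|P'|\ga N$ and nested partitions $\cC_0=\{P'\},\cC_1,\dots,\cC_J$ of $P'$, with $J\lesssim\log N$, as follows. Each cell splits into $O_\eta(1)$ cells at the next level, and the cells of $\cC_J$ have $O_\eta(1)$ points. For each level there are $r,s\ge1$ such that:
\begin{enumerate}[(a)]
\item there are $\la r$ cells, each with $\la N/r$ points;
\item a hyperplane or $(d-1)$-sphere crosses $\la r/s$ cells;
\item a $j$-dimensional sphere meets $\la s^j$ cells.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin with the single cell $P$ and $r=s=1$. If half of the surviving points lie in cells of size at most $2R$, keep those cells and stop. Otherwise apply Lemma~\ref{lem:cells} to each larger cell $C$. Choose a piece of it, of some type $e$, with at least $|C|/(2D_e^\eta)$ points. Keep only the chosen pieces of the most popular type $e$, weighted by $|C|$. Their cells form the next level. Multiply $r$ by $D_e^e$ and $s$ by $D_e$.

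This step retains at least a $D_e^{-2\eta}$ fraction of the points. A crossed cell has a crossed parent, so the bounds of Lemma~\ref{lem:cells} multiply. All the estimates therefore hold up to factors $O(s^{2\eta})$. The cells are nonempty, so $1\le Ns^\eta/r\le Ns^{\eta-1}$ and $s\le N^2$. Finally, restrict every level to the points that survive to the end.
\end{proof}

\subsection{Choosing the scale}
Let $P$ be as in Theorem~\ref{thm:main}, with $N$ large. We may assume that
\begin{equation}\label{eq:bis}
\text{no bisector of two points of $P$ contains more than $N/\log^2N$ points of $P$.}
\end{equation}
Indeed, passing to the points on such a bisector lowers the dimension of the affine hull. This can happen at most $d$ times, and it costs only a power of $\log N$. Put $M=\max_{p\in P}|\Delta_p(P)|$. We may assume $M\le N^{3/4}$.

Apply Lemma~\ref{lem:nested}. For $p\in P$, let $\nu_i(p)=\sum_{C\in\cC_i}|\Delta_p(C)|$. Since $\nu_0(p)\le M$, there is a last level $i$ with $\nu_i(p)\le|P'|/100$. At this level $\nu_i(p)\gtrsim_\eta|P'|$, because the branching and the final cell sizes are bounded. Choose a set $Q\subset P$ of $\gtrsim N/\log N$ points with the same last level. Let $\cC,\nu,r,s$ refer to this level. Thus
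\begin{equation}\label{eq:nu}
N\la\nu(p)\le|P'|/100\qquad(p\in Q).
\end{equation}
Put
\[n=N/r,\qquad\Theta=M/s,\qquad A=Ms^{d-1}/N,\qquad\text{so that}\quad NA\Theta^{d-1}=M^d.\]
We claim that
\begin{equation}\label{eq:params}
\Theta\ga1,\qquad n\la\Theta,\qquad A\ga1.
\end{equation}
By \eqref{eq:nu}, $|\cC|\le|P'|/100$, so $\ga r$ cells have at least two points. By \eqref{eq:bis}, each such cell is crossed by one of the at most $M$ spheres about $p$ for at least half of all $p\in P$. Hence $r\la Mr/s$, which is the first claim. The second follows from $N\la\nu(p)\la Mr/s+r$. The third follows from $N\la\nu(p)\la Ms^{d-1}$.

\begin{lemma}\label{lem:occupancy}
For $0\le f\le d-1$, every $f$-flat contains $\la A\Theta^f$ points of $Q$.
\end{lemma}

\begin{proof}
By (F1) and \eqref{eq:params}, it suffices to bound the size $a$ of a subset $Q'\subset Q$ that is balanced in an $f$-flat $\Phi$. For $x\in P$, consider the affine function $\varphi_x(p)=\|p-x\|^2-\|p\|^2$ on $\Phi$. Let $Y$ be the number of distinct functions that arise. Their graphs are $a$-spanned $f$-flats for the set
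\[Q^+=\{(p,\varphi_x(p)):p\in Q',\ x\in P\},\qquad|Q^+|\le aM.\]

Every $j$-flat contains at most $2M^j$ points of $P$, since within a $j$-flat the distances to $j$ affinely independent points determine a point up to two choices. The projection to $\Phi$ of a flat in $\Phi\times\R$ is either injective or lowers the dimension by one. So every $j$-flat also contains at most $2M^j$ points of $Q^+$. Theorem~\ref{thm:flats} now gives $Y\la M^{f+1}/a$.

Points with the same function $\varphi_x$ have the same distance to every point of $\Phi$. They lie on a sphere of dimension $d-f-1$, possibly a single point. For $p\in Q'$, Lemma~\ref{lem:nested}(c) therefore gives $N\la\nu(p)\la Ys^{d-f-1}$. Hence $a\la M^{f+1}s^{d-f-1}/N=A\Theta^f$.
\end{proof}

\subsection{Counting isosceles triples}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Give each cell of $\cC$ its own classes, and fix a linear order on $P'$. For $p\in Q$ and $x\in P'$, let $y(p,x)$ be the first point $y$ in the cell of $x$ with $\|p-y\|=\|p-x\|$ and $y\not\sim x$, if one exists.

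It exists for at least half of the pairs $(p,x)$. Indeed, for fixed $p$, at most $2\nu(p)\le|P'|/50$ points lie on a sphere about $p$ that meets their cell in at most two points. In any other case of failure, three points of the class of $x$ lie on a sphere about $p$. Then its whole circle does, and $p$ lies on the bisector of two fixed points of that class. For fixed $x$, \eqref{eq:bis} allows only $o(|Q|)$ such points $p$.

Let $Q_{xy}=\{p\in Q:y(p,x)=y\}\subset H(x,y)$. The sizes of these sets sum to $\ga N^2$, and there are $\la Nn$ pairs $(x,y)$ in a common cell. By dyadic pigeonholing, there are $k\ga N/n$ and a set $\cE$ of pairs with $k\le|Q_{xy}|<2k$ and
\begin{equation}\label{eq:pairs}
k|\cE|\ga N^2.
\end{equation}
For each pair in $\cE$, (F1) gives a flat $F(x,y)\subset H(x,y)$ in which at least $2^{-d}k$ points of $Q_{xy}$ are balanced. We may assume these flats all have the same dimension $g$. Let $\cF$ be the set of distinct flats among them. By \eqref{eq:params} and Lemma~\ref{lem:occupancy}, Theorem~\ref{thm:flats} applies to $Q$ once $A$ and $\Theta$ are enlarged by factors $\la1$. Thus
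\begin{equation}\label{eq:F}
k^2|\cF|\la NA\Theta^g.
\end{equation}

\smallskip\noindent\textbf{Case 1: $g\le d-2$.}
The flat $F(x,y)$ and the point $x$ determine $y$. Indeed, suppose $F(x,y)=F(x,y')$. Every point $p$ of this flat is equidistant from $x,y,y'$, so the later of $y,y'$ is never chosen as $y(p,x)$. The flat meets both $Q_{xy}$ and $Q_{xy'}$, so $y=y'$. Therefore $|\cE|\le N|\cF|$. By \eqref{eq:pairs} and \eqref{eq:F},
\[N^2\la(N/k)\,NA\Theta^{d-2}\la NA\Theta^{d-1}=M^d.\]
This gives $M\ga N^{2/d}\ge N^{\alpha_d}$.

\smallskip\noindent\textbf{Case 2: $g=d-1$.}
Now $F(x,y)=H(x,y)$. Put $w(H)=\sum_{C\in\cC}w_C(H)$. By Lemma~\ref{lem:nested} and Theorem~\ref{thm:energy},
\[\sum_Hw(H)^2\la\frac rs\sum_{C\in\cC}T(C)\la\frac{r^2n^{3-\sigma}}s=\frac{N^2n^{1-\sigma}}s.\]
Since $|\cE|\le\sum_{H\in\cF}w(H)$, Cauchy--Schwarz with \eqref{eq:pairs} and \eqref{eq:F} gives
\[N^4\la k^2|\cF|\sum_Hw(H)^2\la\frac{M^dN^2n^{1-\sigma}}s.\]
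Using $n\la M/s$, we get $N^2s^{2-\sigma}\la M^{d+1-\sigma}$. The bound $A\ga1$ says that $s^{d-1}\ga N/M$. Eliminating $s$ gives
\[M\ga N^{(2d-\sigma)/(d^2+1-d\sigma)}.\]
For $d\ge4$ we have $\sigma=2/d$, and the exponent equals $2/d$. For $d=3$ we have $\sigma=1/2$, and it equals $11/17$. Taking $\eta$ small in terms of $d$ and $\eps$ completes the proof.
\end{proof}

\begin{thebibliography}{MPPRS22}

\bibitem[APST04]{APST04} B.~Aronov, J.~Pach, M.~Sharir, and G.~Tardos, \emph{Distinct distances in three and higher dimensions}, Combin. Probab. Comput. 13 (2004).

\bibitem[BCL+26]{BCL26} L.~Barnwal, Y.~Chen, E.~Lee, E.~Palsson, B.~Pulver, and S.~Senger, \emph{Erd\H{o}s distance results for $k$-degenerate graphs with $m$ edges}, arXiv:2611.32669.

\bibitem[ET05]{ET05} G.~Elekes and C.~D. T\'oth, \emph{Incidences of not-too-degenerate hyperplanes}, Proc. 21st Symposium on Computational Geometry, 2005.

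\bibitem[Erd46]{Erd46} P.~Erd\H{o}s, \emph{On sets of distances of $n$ points}, Amer. Math. Monthly 53 (1946).

\bibitem[GK15]{GK15} L.~Guth and N.~H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. 181 (2015).

\bibitem[GZ17]{GZ17} L.~Guth and J.~Zahl, \emph{Curves in $\R^4$ and two-rich points}, Discrete Comput. Geom. 58 (2017).

\bibitem[HW13]{HW13} J.~D. Hauenstein and C.~W. Wampler, \emph{Isosingular sets and deflation}, Found. Comput. Math. 13 (2013).

\bibitem[KMM92]{KMM92} J.~Koll\'ar, Y.~Miyaoka, and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem[Lov77]{Lov77} L.~Lov\'asz, \emph{Flats in matroids and geometric graphs}, Combinatorial Surveys, Academic Press, 1977.

\bibitem[LSZ16]{LSZ16} B.~Lund, A.~Sheffer, and F.~de Zeeuw, \emph{Bisector energy and few distinct distances}, Discrete Comput. Geom. 56 (2016).

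\bibitem[Mat92]{Mat92} J.~Matou\v{s}ek, \emph{Efficient partition trees}, Discrete Comput. Geom. 8 (1992).

\bibitem[MP15]{MP15} J.~Matou\v{s}ek and Z.~Pat\'akov\'a, \emph{Multilevel polynomial partitions and simplified range searching}, Discrete Comput. Geom. 54 (2015).

\bibitem[MPPRS22]{MPPRS22} B.~Murphy, G.~Petridis, T.~Pham, M.~Rudnev, and S.~Stevens, \emph{On the pinned distances problem in positive characteristic}, J. Lond. Math. Soc. 105 (2022).

\bibitem[Nad91]{Nad91} A.~M. Nadel, \emph{The boundedness of degree of Fano varieties with Picard number one}, J. Amer. Math. Soc. 4 (1991).

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{The higher-dimensional Erd\H{o}s distinct-distances conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{The weak pinned planar distance theorem}, preprint, September 2026, github.com/openai/math.

\bibitem[ST06]{ST06} J.~Solymosi and C.~D. T\'oth, \emph{On distinct distances in homogeneous sets in the Euclidean space}, arXiv:math/0503443; Discrete Comput. Geom. 35 (2006).

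\bibitem[ST12]{ST12} J.~Solymosi and T.~Tao, \emph{An incidence theorem in higher dimensions}, Discrete Comput. Geom. 48 (2012).

\bibitem[SV08]{SV08} J.~Solymosi and V.~H. Vu, \emph{Near optimal bounds for the Erd\H{o}s distinct distances problem in high dimensions}, Combinatorica 28 (2008).

\bibitem[TYZ26]{TYZ26} J.~Tidor, H.-H.~H. Yu, and D.~Zakharov, \emph{The Erd\H{o}s distinct distances problem in $\R^3$}, arXiv:2608.14454.

\bibitem[Wal20]{Wal20} M.~N. Walsh, \emph{The polynomial method over varieties}, Invent. Math. 222 (2020).

\bibitem[Wal23]{Wal23} M.~N. Walsh, \emph{Concentration estimates for algebraic intersections}, Amer. J. Math. 145 (2023).

\bibitem[Zah22]{Zah22} J.~Zahl, \emph{Sphere tangencies, line incidences, and Lie's line-sphere correspondence}, Math. Proc. Cambridge Philos. Soc. 172 (2022).

\end{thebibliography}

\end{document}
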